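\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal A}
\newcommand{\cc}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathscr X}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\base}{base}
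\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Multiarc and curve graphs are quasi-isometrically rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kopreski proved that admissible graphs of arc and curve systems on a surface are hierarchically hyperbolic, and that their witness subsurfaces classify them up to equivariant quasi-isometry. We remove the equivariance. On any surface of complexity at least four other than the one-holed surface of genus two, every quasi-isometry from an admissible graph to another is induced by a homeomorphism that matches their witnesses. Thus the coarse geometry of the graph determines both the surface and the hierarchical structure, and the quasi-isometry group has finite index in the extended mapping class group. The result includes the Gromov hyperbolic graphs, and it requires invariance only under a finite-index subgroup of the mapping class group.
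\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $\Sigma=\Sigma_g^b$ is a compact, connected, orientable surface of genus $g$ with $b$ boundary components, and its complexity $\xi=\xi(\Sigma)=3g-3+b$ is at least $2$. The same is assumed of $\Sigma'$. Isotopies may move the boundary. We study the graphs introduced by Kopreski in \cite{Kop}, under a weaker symmetry assumption.

\begin{definition}
A \emph{multiarc and curve graph} on $\Sigma$ is a non-empty simplicial graph $\A$ in which each vertex is a non-empty system of disjoint essential arcs and curves, taken up to isotopy. It is \emph{virtually admissible} if
\begin{enumerate}[label=(\roman*)]
\item it is connected;
\item the natural action of some finite-index subgroup of $\Mod(\Sigma)$ preserves its vertices and edges; and
\item intersection numbers of adjacent vertices are uniformly bounded.
\end{enumerate}
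It is \emph{admissible} if the subgroup can be taken to be $\PMod(\Sigma)$.
\end{definition}

A \emph{domain} is an isotopy class of connected essential subsurfaces other than pairs of pants. Non-peripheral annuli and $\Sigma$ itself are domains. A \emph{witness} for $\A$ is a domain that every vertex of $\A$ cuts, so our witnesses are connected. For a domain $W$, we write $\pi_W$ for subsurface projection to the curve graph $\cc W$, and $d_W(a,b)=\diam(\pi_W(a)\cup\pi_W(b))$.

The main results of \cite{Kop} are that witness projections make an admissible graph hierarchically hyperbolic, and that the witnesses classify it up to $\PMod(\Sigma)$-equivariant quasi-isometry. We show that this structure is preserved by \emph{every} quasi-isometry. Call $\Sigma$ \emph{large} if $\xi(\Sigma)\geq4$ and $\Sigma\not\cong\Sigma_2^1$. Equivalently, $\chi(\Sigma)\leq-4$ and $\Sigma\not\cong\Sigma_0^6$.

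\begin{theorem}\label{thm:rigid}
Let $\A$ and $\A'$ be virtually admissible graphs on $\Sigma$ and $\Sigma'$, with sets of witnesses $\X$ and $\X'$. Suppose that $\Sigma$ is large. For every quasi-isometry $f:\A\to\A'$ there is a homeomorphism $\varphi:\Sigma\to\Sigma'$, unique up to isotopy, such that $\varphi(\X)=\X'$ and
\[
\sup\{d_W(f(a),\varphi(a)) : a\in V(\A),\ W\in\X'\}<\infty .
\]
\end{theorem}

\begin{theorem}\label{thm:class}
Let $\A$ and $\A'$ be as in Theorem~\ref{thm:rigid}.
\begin{enumerate}[label=(\roman*)]
\item $\A$ and $\A'$ are quasi-isometric if and only if some homeomorphism $\Sigma\to\Sigma'$ carries $\X$ to $\X'$.
\item The quasi-isometry group $\QI(\A)$ is isomorphic to the stabilizer of $\X$ in the extended mapping class group $\Mod^\pm(\Sigma)$.
\end{enumerate}
\end{theorem}

For example, consider the arc graph, the nonseparating curve graph, the separating curve graph, and the cut system graph of a large surface. Whenever one of these is non-empty and connected, each of its quasi-isometries lies at bounded distance from a mapping class. For another example, the witnesses of the $k$-multicurve graph are the non-annular domains of complexity greater than $\xi-k$. Hence the $k$-multicurve graphs of large surfaces, whose ranks are computed in \cite{KKS}, are pairwise non-quasi-isometric.

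One step of the proof also gives a dimension bound, for which $\Sigma$ need not be large.

\begin{proposition}\label{prop:asdim}
Every virtually admissible graph $\A$ on $\Sigma$ has $\asdim\A\geq\xi(\Sigma)$.
\end{proposition}

Section~\ref{sec:factored} uses known results on quasiflats to reduce the problem to hyperbolic graphs of multicurves. The new work is in the hyperbolic case. There the vertices that miss a given domain form a \emph{wall}, which is fixed pointwise by a mapping class of infinite order. Conjugating its powers by $f$ gives a sequence of uniform quasi-isometries that almost fix the preimage of the wall. We show that if such a sequence twists around a domain, then it does so at every vertex far from the wall of that domain. It follows that walls pull back into neighborhoods of walls. The argument rests on a cohomological vanishing theorem, proved in Section~\ref{sec:coh}, and is carried out in Section~\ref{sec:hyp}. Its outcome is that $f$ descends to the curve graphs. In Section~\ref{sec:main} we finish by applying the theorem of Rafi and Schleimer \cite{RS}.

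\subsection{Background}

\subsubsection{Low-complexity cases}
Six surfaces with $\xi\geq2$ are not large. Theorem~\ref{thm:rigid} fails for four of them, because $\cc\Sigma_0^5\cong\cc\Sigma_1^2$ and $\cc\Sigma_0^6\cong\cc\Sigma_2^0$. We do not know whether it holds for the other two, $\Sigma_1^3$ and $\Sigma_2^1$. In complexity one the curve graph is a quasi-tree and is not rigid.

\subsubsection{Known rigidity theorems}
Quasi-isometric rigidity was proved for the marking graph by Hamenst\"adt \cite{Ham} and by Behrstock, Kleiner, Minsky, and Mosher \cite{BKMM}. Bowditch \cite{Bow} proved it for the pants graph of all but finitely many surfaces. The case of the curve graph is an input to our proof.

\begin{theorem}[{Rafi--Schleimer \cite[Cor.~1.1, Thm.~1.2]{RS}}]\label{thm:RS}
If $\xi(\Sigma)\geq4$, then every quasi-isometry $\cc\Sigma\to\cc\Sigma'$ lies at bounded distance from the map induced by a homeomorphism $\Sigma\to\Sigma'$. This homeomorphism is unique up to isotopy.
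\end{theorem}

\noindent
This formulation incorporates the Ivanov--Korkmaz--Luo theorem on automorphisms of the curve graph.

Less is known about the other hyperbolic graphs. Aramayona, Parlier, and Webb \cite{APW} show that many of them, including arc graphs and nonseparating curve graphs, are not quasi-isometric to curve graphs. A rigidity theorem for the arc complex of a once-punctured surface appears in a preprint of Aougab and Loving \cite[Thm.~1.3]{AL}. We use neither result. Goldsborough, Hagen, Petyt, and Sisto \cite{GHPS} show that quasi-isometries of well-behaved hierarchically hyperbolic spaces descend to the maximal hyperbolic space. When $\A$ is already hyperbolic, that space is $\A$ itself rather than $\cc\Sigma$.

Rafi and Schleimer use the connectedness of $\partial\cc\Sigma$ to control subsurface projections under a quasi-isometry, and our Proposition~\ref{prop:bend} is a higher-dimensional relative of that step. The vanishing theorem behind it was suggested by Gabai's theorem that $\partial\cc\Sigma$ is $(\xi-2)$-connected \cite{Gab}. We need a uniform statement, and we derive one from Harer's duality theorem instead. Our use of sequences amounts to working in an ultrapower; for the model theory of these graphs, see \cite{DKN}. Proposition~\ref{prop:asdim} may be compared with Kopreski's bound $\asdim\A\geq g-\lceil\chi(\Sigma)/2\rceil$ for hyperbolic admissible graphs \cite{Kop2}, and with the results on curve graphs in \cite[\S18]{Gab}.

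\subsubsection{Subsurface projections}
For a domain $Y$, let $\partial Y$ be the multicurve of its boundary components that are essential in $\Sigma$. For an annulus this is the core. Let $\Mod(Y)\leq\Mod(\Sigma)$ be the group of classes supported in $Y$. It fixes every system that misses $Y$.

Two domains are \emph{disjoint} if they are distinct and have disjoint representatives. We say that $Y$ is \emph{nested} in $Z$ if it is isotopic into $Z$ and is not disjoint from $Z$. Domains that are neither disjoint nor nested \emph{overlap}. If $Y$ overlaps $Z$ or is properly nested in $Z$, then $\partial Y$ cuts $Z$. A family of pairwise disjoint domains has at most $\xi$ members.

Markings are complete and clean, as in \cite{MM2}, and their intersection numbers count both base and transverse curves. When defined, $d_Y(a,b)$ is bounded in terms of $i(a,b)$. We fix $C_0=C_0(\Sigma)$ for which the following standard facts hold.
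\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} If multicurves $x,y$ cut $Y$ and $i(x,y)\leq2$, then $d_Y(x,y)\leq C_0$.
\item\label{P2} If $Y\neq\Sigma$ and every vertex of a geodesic in $\cc\Sigma$ cuts $Y$, then the geodesic has projection of diameter at most $C_0$ in $\cc Y$ \cite[Thm.~3.1]{MM2}.
\item\label{P3} If $Y$ and $Z$ overlap and a multicurve $x$ cuts both, then $d_Y(x,\partial Z)\leq C_0$ or $d_Z(x,\partial Y)\leq C_0$ \cite[Thm.~4.3]{Beh}.
\item\label{P4} For each marking $\mu$ and multicurve $\sigma$, there is a marking $\mu'$ with $\sigma\subset\base\mu'$ such that $d_W(\mu,\mu')\leq C_0$ for all domains $W$ not cut by $\sigma$ \cite[\S3]{BKMM}.
\end{enumerate}

An \emph{$L$-quasi-isometry} is an $(L,L)$-quasi-isometric embedding $h$ for which there is an $(L,L)$-quasi-isometric embedding $\bar h$ with $h\bar h$ and $\bar hh$ within $L$ of the identity. Maps between graphs send vertices to vertices.

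\section{Factored marking graphs}\label{sec:factored}

This section collects consequences of the work of Behrstock, Hagen, and Sisto.

\begin{definition}
A \emph{witness set} is a set $\X$ of domains that contains $\Sigma$, is invariant under a finite-index subgroup of $\Mod(\Sigma)$, and contains every domain into which one of its members can be isotoped. The graph $\M_\X$ is the marking graph with an extra edge from $\mu$ to $g\mu$ whenever $g\in\Mod(U)$ for a domain $U\notin\X$ with $\partial U\subset\base\mu$.
\end{definition}

The witnesses of a virtually admissible graph form a witness set. The marking graph is hierarchically hyperbolic, indexed by possibly disconnected subsurfaces \cite[Thm.~11.1]{BHS2}. Up to quasi-isometry, $\M_\X$ is its factored space with respect to the subsurfaces having no component in $\X$. By \cite[Prop.~2.4]{BHS1}, it is hierarchically hyperbolic with respect to the remaining subsurfaces. The curve graph of a disconnected subsurface has diameter at most $2$, so the projection and uniqueness axioms give:
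\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The maps $\pi_W$, for $W\in\X$, are uniformly coarsely Lipschitz.
\item\label{H2} The distance between two vertices $x,y$ is bounded in terms of $\sup_{W\in\X}d_W(x,y)$.
\end{enumerate}

\subsection{Comparison with multiarc and curve graphs}
For admissible graphs, the hierarchical structure in the next proposition is due to Kopreski \cite{Kop}, building on Vokes \cite{Vok}. The passage to finite-index subgroups is a non-proper Milnor--\v Svarc argument, as in \cite{CC}.

\begin{proposition}\label{prop:model}
Let $\A$ be virtually admissible with witness set $\X$. There is a quasi-isometry $\zeta:\M_\X\to\A$ for which $d_W(\mu,\zeta(\mu))$ is bounded independently of $\mu$ and of $W\in\X$. In particular, $\A$ is hierarchically hyperbolic and satisfies \ref{H1} and \ref{H2}.
\end{proposition}

\begin{proof}
Choose a torsion-free finite-index subgroup $\Gamma\leq\Mod(\Sigma)$ that preserves $\A$. It has finitely many orbits of vertices and edges in $\A$, and it acts freely and cocompactly on the marking graph. Let $\zeta$ be any equivariant map from markings to $V(\A)$. Then $i(\mu,\zeta(\mu))$ is bounded, which gives the claim about projections. Also, $\zeta$ is Lipschitz on the marking graph.

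There are finitely many $\Gamma$-orbits of pairs $(\mu,U)$ with $U\notin\X$ and $\partial U\subset\base\mu$. For each such pair, $\Gamma\cap\Mod(U)$ fixes a vertex of $\A$ that misses $U$, and it has finitely many orbits in $\Mod(U)\mu$. Thus $\zeta(\Mod(U)\mu)$ is uniformly bounded, and $\zeta$ is Lipschitz on $\M_\X$.

Conversely, let $a\in V(\A)$. Cutting $\Sigma$ along $a$ shows that the stabilizer $\Gamma_a$ contains, with finite index, a finite product of commuting groups $\Gamma\cap\Mod(U)$, where $a$ misses each $U$. These $U$ are not in $\X$, so $\Gamma_a$ has bounded orbits in $\M_\X$. Fix a marking $\mu_0$ and orbit representatives $a_i\in V(\A)$. The assignment $\gamma a_i\mapsto\gamma\Gamma_{a_i}\mu_0$ is equivariant and has uniformly bounded values. By finiteness of the orbits, it is coarsely Lipschitz and is a coarse inverse of $\zeta$.
\end{proof}

\subsection{Lowering the rank}
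The \emph{rank} of $\X$ is the largest size $n$ of a pairwise disjoint family in $\X$. If $n\geq2$, let $\X^-$ consist of the members of $\X$ that belong to no such family of size $n$.

The set $\X^-$ is a witness set of smaller rank. Only closure under enlargement needs checking. Suppose that $U_1,\dots,U_n\in\X$ are pairwise disjoint and that $W\in\X$ is isotopic into $U_1$. Then either $W$ is one of the $U_i$, or $W,U_2,\dots,U_n$ are pairwise disjoint. In both cases $W\notin\X^-$.

In the terminology of \cite{BHS3}, the space $\M_\X$ is asymphoric of rank $n$. We use three results from that paper.

\begin{theorem}[{Behrstock--Hagen--Sisto \cite[Thm.~1.15, \S2, Thm.~6.2]{BHS3}}]\label{thm:flats}
Rank is a quasi-isometry invariant of asymphoric hierarchically hyperbolic spaces, and such a space of rank one is hyperbolic. If $\X$ has rank $n\geq2$, then the image of any $(L,L)$-quasi-isometric embedding $\mathbb R^n\to\M_\X$ has diameter in $\M_{\X^-}$ bounded in terms of $L$ and $\X$.
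\end{theorem}

The following is \cite[Cor.~6.3]{BHS3} in our setting, iterated as in \cite{GHPS}.

\begin{lemma}\label{lem:reduce}
Let $f:\M_\X\to\M_{\X'}$ be a quasi-isometry. There are witness sets $\X_1\subset\X$ and $\X_1'\subset\X'$ of rank one such that the same map of markings is a quasi-isometry $\M_{\X_1}\to\M_{\X_1'}$.
\end{lemma}

\begin{proof}
The sets $\X$ and $\X'$ have the same rank $n$, and we may assume that $n\geq2$. By induction and symmetry, it is enough to show that $f:\M_{\X^-}\to\M_{(\X')^-}$ is coarsely Lipschitz. Only the new edges need to be considered. Such an edge joins $\mu$ to $g\mu$, where $g\in\Mod(U_1)$, $\partial U_1\subset\base\mu$, and $U_1,\dots,U_n\in\X$ are pairwise disjoint. Up to the stabilizer of $\X$ there are finitely many pairs $(\mu,U_1)$, so we may fix $\mu$ and all the $U_i$.

By maximality, each member of $\X$ is nested in some $U_i$ or is cut by some $\partial U_i$. The distance formula \cite[Thm.~4.5]{BHS2} therefore shows that the orbit of $\mu$ under $\prod_i\Mod(U_i)$, with the metric from $\M_\X$, is quasi-isometric to a product $\prod_iF_i$. Here $F_i$ is the factored marking graph of $U_i$ indexed by the members of $\X$ nested in $U_i$, or is $\cc U_i$ if $U_i$ is an annulus.

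Each $F_i$ has rank one, so it is hyperbolic. It also has a cobounded isometric action with a loxodromic element. Hence any two of its points lie uniformly near a uniform bi-infinite quasi-geodesic. Taking products, we find that $\mu$ and $g\mu$ lie uniformly near a uniform $n$-dimensional quasiflat. Now apply Theorem~\ref{thm:flats} to the image of this quasiflat under $f$.
\end{proof}

\section{Cohomology with bounded support in the curve graph}\label{sec:coh}

Fix a torsion-free finite-index subgroup $\Gamma\leq\Mod(\Sigma)$. Let $E$ be a contractible simplicial complex on which $\Gamma$ acts freely and cocompactly, such as a triangulated thick part of Teichm\"uller space. Assign a curve to each vertex of $E$, equivariantly. The \emph{shadow} of a set of simplices is the set of curves assigned to their vertices.

Cochains on $E$ have arbitrary support, and their coefficients are in $\mathbb F_2$ unless stated otherwise. Neighborhoods are measured in the $1$-skeleton of $E$.

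\begin{theorem}\label{thm:vanish}
For each $D$ there is $R$ with the following property. Let $a$ be a cocycle on $E$ of degree $j<\xi$ whose support has shadow of diameter at most $D$ in $\cc\Sigma$. Then $a=\delta b$ for a cochain $b$ supported in the $R$-neighborhood of $\supp a$.
\end{theorem}

\noindent
When $j=0$, the conclusion means that $a=0$. We prove the theorem by filtering a suitable coefficient module by induced modules.

\subsection{Modules induced from multicurve stabilizers}
Let $\mathbf C$ be the full curve complex, which has dimension $\xi-1$. Harer \cite{Har} proved that $\mathbf C$ is homotopy equivalent to a wedge of spheres of a single dimension $e$. He also proved that $\Gamma$ is a duality group of dimension $d=2\xi-1-e$, with dualizing module $\St=\widetilde H_e(\mathbf C;\Z)$. That is,
\[
H^j(\Gamma;M)\cong H_{d-j}(\Gamma;\St\otimes M)
\]
for every $\Gamma$-module $M$.

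\begin{lemma}\label{lem:induced}
Let $H$ be the stabilizer in $\Gamma$ of a non-empty multicurve $\eta$, and let $\Lambda$ be any $H$-module. Then $H^j(\Gamma;\Z\Gamma\otimes_H\Lambda)=0$ for $j<\xi$.
\end{lemma}

\begin{proof}
Let $\mathbf C_\eta\subset\mathbf C$ consist of the simplices $\sigma$ for which $\sigma\cup\eta$ does not fill $\Sigma$. We first show that $\mathbf C_\eta$ is contractible. The simplices $\tau$ with $i(\tau,\eta)=0$ form a cone $\mathbf S$. Consider the union of the cells $\sigma\times\tau\subset\mathbf C_\eta\times\mathbf S$ with $i(\sigma,\tau)=0$.

The fiber of this union over $\tau$ is the full subcomplex on the curves that do not cross $\tau$, which is a cone. Its fiber over $\sigma$ is the full subcomplex on the curves that do not cross $\sigma\cup\eta$. This is also a cone, with apex any essential boundary curve of the subsurface filled by $\sigma\cup\eta$. By Quillen's fiber lemma \cite[\S1]{Qui}, both projections are homotopy equivalences. So $\mathbf C_\eta$ is contractible.

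A simplex outside $\mathbf C_\eta$ has finite, hence trivial, stabilizer in $H$. Thus $C_*=C_*(\mathbf C,\mathbf C_\eta;\Z)$ is a complex of free $\Z H$-modules in degrees $0,\dots,\xi-1$. Its only homology is $\St$, in degree $e$. Duality and Shapiro's lemma give
\[
H^j(\Gamma;\Z\Gamma\otimes_H\Lambda)\cong\Tor^{\Z H}_{d-j}(\St,\Lambda)\cong H_{2\xi-1-j}(C_*\otimes_H\Lambda).
\]
If $j<\xi$, then $2\xi-1-j\geq\xi$, and the last group vanishes.
\end{proof}

\subsection{The vanishing theorem}
We recall Kobayashi's observation, for which see \cite[\S4.3]{MM1}. If a sequence of curves converges in $\PML(\Sigma)$ to a lamination that crosses every curve, then the sequence leaves every bounded subset of $\cc\Sigma$.

\begin{lemma}\label{lem:module}
Let $Z$ be a $\Gamma$-set, let $\kappa:Z\to V(\cc\Sigma)$ be equivariant, and let $A\subset Z$ have bounded image under $\kappa$. Let $M_A$ be the module of functions $Z\to\mathbb F_2$ supported in a finite union of translates of $A$. Then $H^j(\Gamma;M_A)=0$ for $j<\xi$.
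\end{lemma}

\begin{proof}
Let $\beta Z$ be the Stone--\v Cech compactification of the discrete set $Z$. Its clopen subsets are the closures of subsets of $Z$, and they form a basis. The map $\kappa$ extends to a continuous equivariant map $\lambda:\beta Z\to\PML(\Sigma)$. The set $\Omega=\bigcup_{g\in\Gamma}g\overline A$ is open. By Kobayashi's observation, $\lambda(p)$ has zero intersection with some curve for every $p\in\Omega$.

For an open set $O\subset\Omega$, let $M(O)$ consist of the functions $Z\to\mathbb F_2$ whose support has closure in $O$. By compactness, $M(\Omega)=M_A$, and $O\mapsto M(O)$ preserves unions of chains. Since $E/\Gamma$ is compact, $H^j(\Gamma;-)$ commutes with direct limits. Zorn's lemma therefore gives a maximal $\Gamma$-invariant open set $O\subset\Omega$ such that $H^j(\Gamma;M(O))=0$ for all $j<\xi$. Suppose that $O\neq\Omega$.

For a non-empty relatively open set $P\subset\Omega\setminus O$, let $F(P)$ be the possibly disconnected subsurface filled by the curves
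\[
\{c : i(\lambda(p),c)=0\text{ for all }p\in P\}.
\]
Then $F(P)\neq\Sigma$, since a non-zero measured lamination crosses some member of each filling set of curves. The locally compact Hausdorff space $\Omega\setminus O$ is covered by the countably many closed sets $\{p:i(\lambda(p),c)=0\}$. By Baire's theorem, $F(P)$ is non-empty for some $P$.

Shrinking $P$ can only enlarge $F(P)$, and ascending chains of essential subsurfaces stabilize. So we may assume that $F(P')=F(P)$ for every non-empty open $P'\subset P$. Let $H$ be the stabilizer in $\Gamma$ of the non-empty multicurve $\partial F(P)$. If $gP$ meets $P$, then
\[
gF(P)=F(gP)=F(gP\cap P)=F(P),
\]
so $g\in H$. Hence the sets $gHP$, for $gH\in\Gamma/H$, are pairwise disjoint.

The set $O'=O\cup\Gamma P$ is open and invariant. We claim that
\[
M(O')/M(O)=\bigoplus_{gH\in\Gamma/H}M(O\cup gHP)/M(O).
\]
The summands span because a compact open subset of $O'$ has a finite clopen partition subordinate to the open sets $O\cup gHP$. The sum is direct because each of these open sets meets the union of the others only in $O$.

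Thus $M(O')/M(O)$ is induced from $H$. Lemma~\ref{lem:induced} and the long exact sequence give $H^j(\Gamma;M(O'))=0$ for $j<\xi$. This contradicts the maximality of $O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
To obtain a uniform $R$, we treat all cocycles at once. Let $(a_i)_{i\in I}$ be the family of all non-zero $j$-cocycles that satisfy the hypothesis. Choose a curve $c_i$ in the shadow of $\supp a_i$. Put $Z=\Gamma\times I$ and $\kappa(g,i)=gc_i$. The formula
\[
\alpha(\sigma)(g,i)=a_i(g^{-1}\sigma)
\]
defines an equivariant cocycle $\alpha$ on $E$ with values in the functions on $Z$.

Let $A$ be the union of the supports of the $\alpha(\sigma)$, as $\sigma$ runs over a finite set of orbit representatives of $j$-simplices. If $(g,i)\in A$, then $gc_i$ lies within $D$ of the shadow of one of these representatives. So $\kappa(A)$ is bounded. By Lemma~\ref{lem:module}, $\alpha=\delta\alpha'$ for an equivariant cochain $\alpha'$ with values in $M_A$. Setting $b_i(\tau)=\alpha'(\tau)(1,i)$, we have $\delta b_i=a_i$.

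There is a finite set $S\subset\Gamma$ such that $\alpha'(\tau)$ is supported in $SA$ for each of finitely many orbit representatives $\tau$ of $(j-1)$-simplices. Suppose that $b_i(g^{-1}\tau)=\alpha'(\tau)(g,i)$ is non-zero. Then $g=sh$, where $s\in S$ and $h^{-1}\sigma\in\supp a_i$ for a representative $\sigma$. The distance from $g^{-1}\tau$ to $h^{-1}\sigma$ equals the distance from $s^{-1}\tau$ to $\sigma$, which takes only finitely many values.
\end{proof}

\subsection{Maps to complexes of small dimension}
Let $B\subset E$ be a subcomplex, and let $\psi:B\to N$ be a continuous map to a simplicial complex. For a vertex $U$ of $N$, let $B_U$ be the union of the closed simplices of $B$ whose images meet the open star of $U$. We call $\psi$ \emph{$D$-controlled} if the shadow of each $B_U$ has diameter at most $D$.

\begin{corollary}\label{cor:control}
For each $D$ there is $R$ with the following property. Let $z$ be a $k$-cocycle on $E$, and let $B$ be a subcomplex that contains every simplex with a face in $\supp z$. Suppose that there is a $D$-controlled map $\psi:B\to N$ with $k+\dim N<\xi$. Then $z=\delta b$ for a cochain $b$ supported in the $R$-neighborhood of $B$.
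\end{corollary}

\begin{proof}
Homotope $\psi$ to a cellular map, skeleton by skeleton, keeping each simplex $\sigma$ inside the smallest subcomplex that contains $\psi(\sigma)$. For a simplex $\tau$ of $N$, let $w_\tau$ be the pullback of the cochain dual to $\tau$ under this cellular map, extended by zero outside $B$. Order the vertices of $E$, and put $a_\tau=z\smile w_\tau$. This cochain has degree $k+\dim\tau$ and is supported in $B_\tau=\bigcap_{U\in\tau}B_U$.

Write $\tau'>\tau$ if $\tau$ is a codimension-one face of $\tau'$. On $B$ we have $\delta w_\tau=\sum_{\tau'>\tau}w_{\tau'}$ and $\sum_Uw_U=1$. A cup product with $z$ vanishes on simplices outside $B$, so on all of $E$ we have
\begin{equation}\label{eq:cech}
\delta a_\tau=\sum_{\tau'>\tau}a_{\tau'},\qquad \sum_{U\in N^{(0)}}a_U=z.
\end{equation}
The family $(B_\tau)$ is locally finite, and so are its neighborhoods of any fixed radius. Hence these sums and those below are locally finite.

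We eliminate the $a_\tau$ in order of decreasing dimension. Suppose that \eqref{eq:cech} holds, that $a_\tau=0$ for $\dim\tau>m$, and that each $a_\tau$ is supported within a distance of $B_\tau$ bounded in terms of $D$. If $\dim\tau=m$, then $a_\tau$ is a cocycle of degree $k+m<\xi$ with uniformly bounded shadow. By Theorem~\ref{thm:vanish}, $a_\tau=\delta b_\tau$, where $b_\tau$ is supported uniformly near $B_\tau$.

If $m>0$, replace each of these $a_\tau$ by $0$, and add $b_\tau$ to $a_\sigma$ for every $\sigma<\tau$. The support condition persists because $B_\tau\subset B_\sigma$. The equations \eqref{eq:cech} persist over $\mathbb F_2$, because a codimension-two face of $\tau$ lies in exactly two codimension-one faces, and an edge has two vertices. When $m=0$ we obtain $z=\delta\sum_Ub_U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:asdim}]
Take $\Gamma$ to preserve $\A$, and choose an equivariant map $q:E^{(0)}\to V(\A)$. Suppose that $\asdim\A<\xi$. Then $V(\A)$ has a partition into uniformly bounded sets such that the image under $q$ of each simplex meets at most $\xi$ parts. Sending $v$ to the part containing $q(v)$ defines a simplicial map from $E$ to a complex of dimension less than $\xi$. This map is controlled, by \ref{H1}. Corollary~\ref{cor:control} then says that the constant $0$-cocycle $1$ is zero, which is absurd.
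\end{proof}

\section{Quasi-isometries of hyperbolic multicurve graphs}\label{sec:hyp}

In this section all witness sets have rank one. Such a set $\X$ contains no annulus. Indeed, since $\xi\geq2$, an annulus has a non-pants complementary component, and this would be a disjoint member of $\X$.

Following Vokes \cite{Vok}, but with a slightly larger set of edges, let $\K=\K_\X$ be the graph of multicurves that cut every member of $\X$. Distinct vertices $x,y$ are adjacent if $i(x,y)\leq2$. This graph contains the pants graph, and every vertex is within distance one of a pants decomposition, so $\K$ is connected.

If $Y\notin\X$, then some vertex misses $Y$. To find one, extend $\partial Y$ to a pants decomposition and delete the curves that cut $Y$. Thus $\K$ is virtually admissible with witness set $\X$, and it satisfies \ref{H1} and \ref{H2}.

\begin{theorem}\label{thm:descend}
Let $\X$ and $\X'$ be witness sets of rank one on $\Sigma$ and $\Sigma'$, with $\Sigma$ large. For every quasi-isometry $f:\K_\X\to\K_{\X'}$ there is $C$ such that
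\[
C^{-1}d_\Sigma(x,y)-C\leq d_{\Sigma'}(fx,fy)\leq C\,d_\Sigma(x,y)+C
\]
for all vertices $x,y$.
\end{theorem}

\subsection{Walls}
The \emph{wall} of a domain $Y$ is the set $Q_Y$ of vertices of $\K$ that miss $Y$. It is empty exactly when $Y\in\X$, in which case distances to it are infinite. If $Y$ is nested in $Z$, then $Q_Z\subset Q_Y$. No vertex of $Q_Y$ crosses $\partial Y$, so walls have uniformly bounded projections to $\cc\Sigma$. By \ref{P1}, if $x$ and $y$ are joined by a path of length $n$ that avoids $Q_Y$, then
\begin{equation}\label{eq:lip}
d_Y(x,y)\leq C_0(n+1).
\end{equation}

\begin{lemma}\label{lem:intersect}
There is a non-decreasing function $\theta$, with $\theta(R)\geq R$, such that the following holds. If $Y_1,\dots,Y_k\notin\X$ are pairwise disjoint and $d(x,Q_{Y_j})\leq R$ for all $j$, then $d(x,\bigcap_jQ_{Y_j})\leq\theta(R)$.
\end{lemma}

\begin{proof}
Complete $x$ to a marking $\mu$. Apply \ref{P4} to $\mu$ and $\sigma=\bigcup_j\partial Y_j$ to obtain $\mu'$. Let $y$ be obtained from $\base\mu'$ by deleting the curves that cut some $Y_j$. Each complementary component of $y$ is a pair of pants or one of the $Y_j$. Hence $y$ is a vertex of $\K$, and it lies in $\bigcap_jQ_{Y_j}$.

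Let $W\in\X$. If $\sigma$ does not cut $W$, then $d_W(x,y)\leq C_0$. Otherwise some curve $c\in\partial Y_j$ cuts $W$. Choose $x'\in Q_{Y_j}$ within $R$ of $x$. Neither $x'$ nor $y$ crosses $c$, so \eqref{eq:lip} and \ref{P1} give $d_W(x,y)\leq C_0(R+3)$. Now apply \ref{H2}.
\end{proof}

The next lemma is the only step in this section that uses largeness directly.

\begin{lemma}\label{lem:spare}
Suppose that $\Sigma$ is large and that $Y_1,\dots,Y_\xi\notin\X$ are pairwise disjoint. Then for some $j$, every vertex of $\bigcap_{i\neq j}Q_{Y_i}$ lies within distance one of $Q_{Y_j}$.
\end{lemma}

\begin{proof}
Let $c_i$ be the core of $Y_i$ if $Y_i$ is an annulus, and a non-peripheral curve in $Y_i$ otherwise. These curves form a pants decomposition $P$. Its dual graph is connected, has $-\chi(\Sigma)\geq4$ vertices, and has valence at most $3$.

Some two edges of this graph have no common vertex. If not, a spanning tree would be a star, necessarily with three edges. Any further edge would avoid the center, and so would be disjoint from an edge of the star. The dual graph would therefore be the star itself, giving $\Sigma\cong\Sigma_0^6$.

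Let $W_i$ be the complexity-one component of the complement of $P\setminus\{c_i\}$. We have shown that two of the $W_i$ are disjoint, so some $W_j$ is not in $\X$. Then $P\setminus\{c_j\}$ is a vertex of $\K$, and it lies in $Q_{Y_j}$. Every vertex of $\bigcap_{i\neq j}Q_{Y_i}$ has zero intersection with it.
\end{proof}

\subsection{Bounded sequences}
Fix a non-principal ultrafilter $\omega$ on $\mathbb N$ and a marking $\mu_0$. The phrase ``almost all'' refers to $\omega$. For bounded sequences $\bx=(x_t)$ and $\by=(y_t)$ of vertices of $\K$, put
\[
d(\bx,\by)=\lim_\omega d(x_t,y_t),\qquad d(\bx,Q_Y)=\lim_\omega d(x_t,Q_Y).
\]
When finite, these values are attained for almost all $t$. We regard vertices as constant sequences.

\begin{definition}
A domain $Y$ \emph{diverges along} $\bx$ if almost all $x_t$ cut $Y$ and $\lim_\omega d_Y(\mu_0,x_t)=\infty$. If $Y$ is maximal under nesting among the domains that diverge along $\bx$, put $r_Y(\bx)=d(\bx,Q_Y)$. Otherwise put $r_Y(\bx)=0$.
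\end{definition}

By \ref{H1}, no member of $\X$ diverges along a bounded sequence. So $r_Y(\bx)$ is always finite.

\begin{lemma}\label{lem:seq}
Let $\bx$ and $\by$ be bounded sequences.
\begin{enumerate}[label=(\roman*)]
\item If $d(\bx,\by)<d(\bx,Q_Y)$, then $Y$ diverges along $\bx$ if and only if it diverges along $\by$.
\item $|r_Y(\bx)-r_Y(\by)|\leq d(\bx,\by)$ for every $Y$.
\item The domains $Y$ with $r_Y(\bx)>0$ are pairwise disjoint.
\item If no domain diverges along $\bx$, then almost all $x_t$ are equal to one vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For almost all $t$, a geodesic from $x_t$ to $y_t$ avoids $Q_Y$. Apply \eqref{eq:lip}.

(ii) It suffices to show that $r_Y(\by)\geq r_Y(\bx)-d(\bx,\by)$, and we may assume that the right side is positive. Then (i) applies to $Y$ and to every domain in which $Y$ is nested. So $Y$ is also maximal among the domains that diverge along $\by$, and the triangle inequality gives the claim.

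(iii) Two such domains are not nested, by maximality. They do not overlap, by \ref{P3}.

(iv) Realize the $x_t$ geodesically in a fixed hyperbolic metric, and let the lamination $\lambda$ be their $\omega$-limit in the Hausdorff topology. If $\lambda$ is a multicurve, then $x_t=\lambda$ for almost all $t$. Otherwise, either $\lambda$ has a minimal component that fills a non-annular domain $Y$, or some leaf of $\lambda$ spirals onto a closed leaf. In the second case, let $Y$ be the annulus about that closed leaf.

Any sequence of multicurves converging to $\lambda$ eventually cuts $Y$, and its projections leave every bounded subset of $\cc Y$. In the first case this is Kobayashi's argument applied in $Y$. In the second, the multicurves cross the closed leaf at angles tending to zero, so their twisting about it tends to infinity. The Hausdorff topology is metrizable, so for each $n$ all multicurves $x$ in some neighborhood of $\lambda$ cut $Y$ and satisfy $d_Y(\mu_0,x)>n$. Thus $Y$ diverges along $\bx$.
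\end{proof}

\begin{lemma}\label{lem:depth}
For each $R$ there is $\Delta(R)$ such that the following holds. If $\bx$ is a bounded sequence and $d(\bx,w)>\Delta(R)$ for every vertex $w$, then $r_Y(\bx)>R$ for some $Y$.
\end{lemma}

\begin{proof}
Put $R_0=R$, $R_{k+1}=\theta(R_k)$, and $\Delta(R)=R_\xi$. Suppose that $r_Y(\bx)\leq R$ for all $Y$. Every domain $Y$ that diverges along $\bx$ is nested in a maximal one, and hence satisfies $d(\bx,Q_Y)\leq R$.

Starting from $\bx^0=\bx$, we construct pairwise disjoint domains $Y_1,\dots,Y_k$ and a bounded sequence $\bx^k$ in $\bigcap_{j\leq k}Q_{Y_j}$ with $d(\bx,\bx^k)\leq R_k$. Suppose that these are given, and that some domain $Y_{k+1}$ diverges along $\bx^k$.

The domain $Y_{k+1}$ is not nested in any $Y_j$ with $j\leq k$, since the terms of $\bx^k$ miss $Y_j$. It is not cut by $\partial Y_j$, since \ref{P1} would then bound the projections of $\bx^k$. So it is disjoint from each $Y_j$. Moreover, $d(\bx,Q_{Y_{k+1}})\leq R_k$. Indeed, if this distance were greater than $R_k$, then $Y_{k+1}$ would diverge along $\bx$ by Lemma~\ref{lem:seq}(i), and the distance would be at most $R$. Applying Lemma~\ref{lem:intersect} to almost all terms of $\bx$ now gives $\bx^{k+1}$.

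The process stops at some $k\leq\xi$. By Lemma~\ref{lem:seq}(iv), almost all terms of $\bx^k$ equal one vertex $w$. Then $d(\bx,w)\leq\Delta(R)$.
\end{proof}

Let $N$ be the simplicial complex whose vertices are the domains outside $\X$ and whose simplices are the pairwise disjoint families. It has dimension $\xi-1$. The functions $r_Y$ give maps to $N$, and Lemma~\ref{lem:spare} lets us save one dimension.

\begin{lemma}\label{lem:nerve}
Suppose that $\Sigma$ is large. For each $s$ there is $\Delta'(s)$ with the following property. Let a bounded sequence $\bx_v$ be assigned to each vertex $v$ of a simplicial complex $B$. Assume that $d(\bx_v,\bx_{v'})\leq s$ for adjacent $v,v'$, and that $d(\bx_v,w)>\Delta'(s)$ for all $v$ and all $w\in V(\K)$.

Then there is a continuous map $\psi:B\to N^{(\xi-2)}$ such that, whenever the image of a closed simplex $\sigma$ meets the open star of $U$, the domain $U$ diverges along $\bx_v$ for every vertex $v$ of $\sigma$.
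\end{lemma}

\begin{proof}
Put $m=\theta(2s+1)+2$ and $\Delta'(s)=\Delta(m+2s)$. Extend $v\mapsto r_U(\bx_v)$ affinely over simplices to a function $\tilde r_U$ on $B$. If $p$ lies in a closed simplex with vertex $v$, then Lemma~\ref{lem:seq}(ii) gives
\begin{equation}\label{eq:interp}
|\tilde r_U(p)-r_U(\bx_v)|\leq s.
\end{equation}
Define
\[
u_U(p)=\min\{m,\max\{0,\tilde r_U(p)-s\}\}.
\]
By \eqref{eq:interp}, $u_U(p)\leq r_U(\bx_v)$. So the domains with $u_U(p)>0$ diverge along $\bx_v$, and they span a simplex of $N$ by Lemma~\ref{lem:seq}(iii). By Lemma~\ref{lem:depth} and \eqref{eq:interp}, $\max_Uu_U(p)=m$. Rescaling the $u_U(p)$ to have sum one defines a continuous map $\psi_0:B\to N$ with the required divergence property.

We show that $\psi_0$ misses an interior point of each top-dimensional simplex $\{Y_1,\dots,Y_\xi\}$. Take $j$ from Lemma~\ref{lem:spare}. Consider the point whose barycentric coordinates are proportional to $m$ at $Y_j$ and to $1$ at the other vertices. If this point is $\psi_0(p)$, then $u_{Y_j}(p)=m$ and $u_{Y_i}(p)=1$ for $i\neq j$, since the largest coordinate of $u(p)$ is $m$.

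For $i\neq j$, \eqref{eq:interp} then gives $0<r_{Y_i}(\bx_v)\leq2s+1$, so $d(\bx_v,Q_{Y_i})\leq2s+1$. Lemmas~\ref{lem:intersect} and \ref{lem:spare} imply
\[
u_{Y_j}(p)\leq d(\bx_v,Q_{Y_j})\leq\theta(2s+1)+1<m,
\]
a contradiction.

Let $\psi$ be $\psi_0$ followed by radial projection from the missed point in each top-dimensional simplex. A coordinate that vanishes at $\psi_0(p)$ also vanishes at $\psi(p)$, so the divergence property is retained.
\end{proof}

\subsection{Twisting about a wall}
Let $\K'=\K_{\X'}$ be a second graph of the same kind, possibly on another surface. An \emph{$L$-sequence} $\bh:\K\to\K'$ is a sequence of $L$-quasi-isometries $h_t$ such that $\bh z=(h_tz)$ is bounded for each vertex $z$.

\begin{lemma}\label{lem:twist}
For each $L$ there is $L'$ with the following property. Let $\bh:\K\to\K'$ be an $L$-sequence, let $Y\notin\X'$, and put $\rho(z)=d(\bh z,Q_Y)$. Then there is an $L'$-sequence $\bg:\K\to\K$ such that, for all vertices $z$ and $w$,
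\[
d(\bg z,z)\leq L'\rho(z)+L'\qquad\text{and}\qquad d(\bg z,w)\geq\rho(z)/L'-L'.
\]
\end{lemma}

\begin{proof}
Choose $T\in\Mod(Y)$ that is loxodromic on $\cc Y$. After passing to a power, $T$ preserves $\X'$. It is then an isometry of $\K'$ that fixes $Q_Y$ pointwise. Hence $d(T^nx,x)\leq2d(x,Q_Y)$ for all $x\in V(\K')$ and all $n$.

For fixed $x,y\in V(\K')$, we also have $d(T^nx,y)\geq d(x,Q_Y)$ for all sufficiently large $n$. Indeed, if this inequality fails, then $x$ cuts $Y$ and a geodesic from $T^nx$ to $y$ avoids $Q_Y$. In that case \eqref{eq:lip} bounds $d_Y(T^nx,y)$ independently of $n$, which is possible for only finitely many $n$.

Enumerate the vertices of $\K$ as $z_1,z_2,\dots$, and choose $n_t$ so that
\[
d(T^{n_t}h_tz_i,h_tz_j)\geq d(h_tz_i,Q_Y)\quad\text{for all }i,j\leq t.
\]
Put $g_t=\bar h_tT^{n_t}h_t$. These are quasi-isometries with constants depending only on $L$. They satisfy $d(g_tz,z)\leq2L\,d(h_tz,Q_Y)+2L$ for all $t$. For fixed $z,w$ and all large $t$, they also satisfy $d(g_tz,w)\geq d(h_tz,Q_Y)/L-2L$.
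\end{proof}

We can now show that an $L$-sequence cannot twist one part of the graph around a wall while leaving another part untwisted.

\begin{proposition}\label{prop:bend}
Suppose that $\K$ is quasi-isometric to a graph of the same kind on a large surface. For each $L$ there is $R$ with the following property. Let $\bh:\K\to\K'$ be an $L$-sequence and let $Y\notin\X'$. If $x,y$ are vertices with $d(\bh x,Q_Y)>R$ and $d(\bh y,Q_Y)>R$, then $Y$ diverges along $\bh x$ if and only if it diverges along $\bh y$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:seq}(i), we may move $x$ and $y$ a bounded distance at the cost of increasing $R$. After precomposing with a fixed quasi-isometry, we may therefore assume that the surface $\Sigma$ of $\K$ is itself large.

Take $\Gamma$ and $E$ as in Section~\ref{sec:coh}, with $\Gamma$ preserving $\X$. Choose an equivariant map $q:E^{(0)}\to V(\K)$. Its image is coarsely dense, so we may assume that it contains $x$ and $y$. Let $s$ bound the distance between the images of adjacent vertices. With $L'$ from Lemma~\ref{lem:twist}, put $\ell=Ls+L$ and $s'=L's+L'$. Choose $R_1>\ell$ so that
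\[
(R_1-\ell)/L'-L'>\Delta'(s').
\]
These constants do not depend on $\bh$ or $Y$.

For $v\in E^{(0)}$, write $\rho(v)=d(\bh q(v),Q_Y)$. This function changes by at most $\ell$ along an edge. Let
\[
S=\{v\in E^{(0)} : \rho(v)>R_1\text{ and $Y$ diverges along }\bh q(v)\}.
\]
Let $B$ be the union of the closed simplices that have vertices both inside and outside $S$. Suppose that $v\in S$ is adjacent to $v'\notin S$. Since $R_1>\ell$, Lemma~\ref{lem:seq}(i) shows that $Y$ diverges along $\bh q(v')$. Hence $\rho(v')\leq R_1$. It follows that
\[
R_1-\ell\leq\rho(v)\leq R_1+\ell\quad\text{for every vertex $v$ of }B.
\]

Let $\bg$ be given by Lemma~\ref{lem:twist}, and put $\bx_v=\bg q(v)$ for each vertex $v$ of $B$. By the choice of $R_1$, these sequences satisfy the hypotheses of Lemma~\ref{lem:nerve} with constant $s'$. We obtain a map $\psi:B\to N^{(\xi-2)}$.

We check that $\psi$ is controlled. If $v$ is a vertex of $B_U$, then $U$ diverges along $\bx_v$. It does not diverge along the constant sequence $q(v)$. So Lemma~\ref{lem:seq}(i) gives
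\[
d(q(v),Q_U)\leq d(q(v),\bx_v)\leq L'(R_1+\ell)+L'.
\]
Walls have uniformly bounded projections to $\cc\Sigma$, and by equivariance the shadow of $v$ is uniformly close to $\pi_\Sigma(q(v))$. Thus $\psi$ is $D$-controlled, with $D$ independent of $\bh$ and $Y$.

Apply Corollary~\ref{cor:control} to the $1$-cocycle $\delta\mathbf 1_S$, noting that $1+(\xi-2)<\xi$. We get $\delta\mathbf 1_S=\delta b$, where $b$ is supported in the $R_2$-neighborhood of $B$ and $R_2$ depends only on $D$. Since $E$ is connected, $\mathbf 1_S-b$ is constant. So $\mathbf 1_S$ is constant outside that neighborhood. In particular, it is constant on the set of vertices where $\rho>R_1+\ell(R_2+1)$. The proposition holds with $R=R_1+\ell(R_2+1)$.
\end{proof}

\subsection{Descent to the curve graph}

\begin{lemma}\label{lem:walls}
Let $\K$ be as in Proposition~\ref{prop:bend}, and let $f:\K\to\K'$ be an $L$-quasi-isometry. There is $C$ such that, for each $Y\notin\X'$, the set $\{x:d(fx,Q_Y)\leq L\}$ lies in the $C$-neighborhood of a single wall of $\K$.
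\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:twist} with $h_t=f$, obtaining $\rho$ and an $L'$-sequence $\bg:\K\to\K$. Let $R$ be the constant of Proposition~\ref{prop:bend} for $L'$-sequences from $\K$ to itself.

The wall $Q_Y$ has bounded projection to $\cc\Sigma'$, so it is not coarsely dense in $\K'$. Since $f$ is coarsely surjective, $\rho$ is unbounded. Choose $z$ with $\rho(z)/L'-L'>\Delta(R)$. By Lemma~\ref{lem:depth}, some domain $U$ diverges along $\bg z$ and satisfies $d(\bg z,Q_U)>R$.

Put $C=L'L+L'+R$. Suppose that $\rho(x)\leq L$ and $d(x,Q_U)>C$. Then $d(\bg x,x)\leq L'L+L'$, so $d(\bg x,Q_U)>R$. By Lemma~\ref{lem:seq}(i), $U$ does not diverge along $\bg x$. This contradicts Proposition~\ref{prop:bend}, applied to $x$ and $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descend}]
Let $f$ be an $L$-quasi-isometry. By Lemma~\ref{lem:walls} and \ref{H1}, there is $C_1$ such that $d_\Sigma(x,y)\leq C_1$ whenever $fx$ and $fy$ lie within $L$ of a common wall.

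For arbitrary $x$ and $y$, choose a path $c_0,\dots,c_n$ in $\cc\Sigma'$ from a curve of $fx$ to a curve of $fy$, with $n\leq d_{\Sigma'}(fx,fy)$. Put $x_0=x$ and $x_{n+1}=y$. For $1\leq i\leq n$, choose $x_i$ so that $fx_i$ lies within $L$ of a pants decomposition containing $c_{i-1}$ and $c_i$. Then $fx_i$ and $fx_{i+1}$ lie within $L$ of the wall of the annulus about $c_i$. Hence
\[
d_\Sigma(x,y)\leq C_1\bigl(d_{\Sigma'}(fx,fy)+1\bigr).
\]
The graph $\K_{\X'}$ is quasi-isometric to $\K_\X$, so it too satisfies the hypothesis of Proposition~\ref{prop:bend}. The same argument therefore applies to $\bar f$, and together with \ref{H1} it gives the other inequality.
\end{proof}

\section{Rigidity of multiarc and curve graphs}\label{sec:main}

We return to witness sets of arbitrary rank. It remains to show that a quasi-isometry is determined by its effect on the curve graph.

\begin{lemma}\label{lem:identity}
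Let $\X$ and $\X'$ be witness sets on $\Sigma$. Let $f:\M_\X\to\M_{\X'}$ be a quasi-isometry with $d_\Sigma(\mu,f\mu)\leq D$ for all markings $\mu$. Then $d_W(\mu,f\mu)$ is bounded independently of $\mu$ and of $W\in\X'$. Moreover, $\X=\X'$.
\end{lemma}

\begin{proof}
There are finitely many orbits of markings, and $\cc\Sigma$ is unbounded. So there is $n$ such that every marking $\mu$ is within $n$ elementary moves of two markings $\mu_1,\mu_2$ with $d_\Sigma(\mu_1,\mu_2)>2D+10$.

Let $W\in\X'\setminus\{\Sigma\}$. For one of these markings, say $\mu_1$, all base curves have distance greater than $D+2$ from $\partial W$. Every vertex of a geodesic from $\base\mu_1$ to $\base f\mu_1$ then cuts $W$. By \ref{P2} and \ref{P1}, $d_W(\mu_1,f\mu_1)$ is uniformly bounded. So are $d_W(\mu,\mu_1)$ and $d_W(f\mu,f\mu_1)$, by \ref{H1} for $\M_{\X'}$. This proves the first assertion.

By \ref{H2}, $f$ lies at bounded distance in $\M_{\X'}$ from the identity map of markings. Hence the identity is a quasi-isometry $\M_\X\to\M_{\X'}$. Let $U$ be a domain and let $\partial U\subset\base\mu$. If $U\notin\X$, then $\Mod(U)\mu$ is bounded in $\M_\X$ by definition. If $U\in\X$, then it is unbounded by \ref{H1}. The same holds for $\X'$, so $\X=\X'$.
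\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
By Proposition~\ref{prop:model}, we may regard $f$ as a quasi-isometry $\M_\X\to\M_{\X'}$. This changes witness projections by a bounded amount. By Lemma~\ref{lem:reduce}, $f$ is also a quasi-isometry $\M_{\X_1}\to\M_{\X_1'}$, where $\X_1$ and $\X_1'$ have rank one.

Proposition~\ref{prop:model} identifies these last two graphs with $\K_{\X_1}$ and $\K_{\X_1'}$, coarsely preserving projections to $\cc\Sigma$ and $\cc\Sigma'$. These projections are surjective. So Theorem~\ref{thm:descend} shows that $\base\mu\mapsto\base f\mu$ coarsely defines a quasi-isometry $\cc\Sigma\to\cc\Sigma'$.

By Theorem~\ref{thm:RS}, there is a homeomorphism $\varphi:\Sigma\to\Sigma'$, unique up to isotopy, such that $d_{\Sigma'}(f\mu,\varphi\mu)$ is bounded. Apply Lemma~\ref{lem:identity} to $\varphi^{-1}f:\M_\X\to\M_{\varphi^{-1}(\X')}$. It gives $\varphi(\X)=\X'$ and the required bound on all witness projections.
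\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
A homeomorphism $\varphi$ with $\varphi(\X)=\X'$ induces an isomorphism $\M_\X\to\M_{\X'}$. By Proposition~\ref{prop:model}, it therefore induces a quasi-isometry $\A\to\A'$, and the homeomorphism that Theorem~\ref{thm:rigid} associates to this quasi-isometry is $\varphi$. Together with Theorem~\ref{thm:rigid}, this proves (i).

Now take $\A'=\A$. By uniqueness, $f\mapsto\varphi$ defines a homomorphism from $\QI(\A)$ to the stabilizer of $\X$ in $\Mod^\pm(\Sigma)$. We have just seen that it is surjective. It is injective by \ref{H2}.
\end{proof}

\end{document}
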